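# Resolution is fixed-parameter in incidence treewidth, and the dependence is doubly exponential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every unsatisfiable CNF formula with $n$ variables and clauses and incidence treewidth $k$ has a resolution refutation of length $f(k,\varepsilon)\,n^{1+\varepsilon}$, for every $\varepsilon>0$. This settles an open problem in proof complexity. We also prove a matching lower bound: for $k\le\log n$, the worst-case refutation length is $n^{\Theta(1+k/\log(2+(\log n)/k))}$. Hence the dependence on $k$ is necessarily doubly exponential, although satisfiability can be decided in time $2^{O(k)}n^{O(1)}$.

## 1. Introduction

The *incidence graph* of a CNF formula joins each clause to the variables occurring in it. Its treewidth is the *incidence treewidth* of the formula. Let $L(n,k)$ be the maximum length of a shortest resolution refutation, over all unsatisfiable CNFs with at most $n$ variables and clauses in total and incidence treewidth at most $k$. Logarithms are binary.

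Satisfiability is decidable in time $2^{O(k)}n^{O(1)}$ by dynamic programming [13]. It has been open whether resolution has a fixed-parameter bound
$$L(n,k)\le f(k)\,n^{O(1)}.$$
Szeider discussed the question at Dagstuhl in 2019 [5, §4.14]. Calì and Razgon [3] call it a well-known open problem, and Cai and Li [2] list it as open in October 2026.

### Previous results

- Fixed-parameter bounds are known for the more restrictive parameters primal treewidth [12] and incidence pathwidth (Imanishi [7]).
- Calì and Razgon [3] give a fixed-parameter bound for formulas that have bounded "one-sided" incidence treewidth after boundedly many clauses are deleted.
- Cai and Li [2] prove the bound $n\,d^{O(k)}$ for clauses of width at most $d$, and fixed-parameter bounds for two weighted variants of incidence treewidth. They also obtain length $2^{O(k)}n$ in the stronger system of DNF-resolution.

For general formulas, the best upper bound was $n^{O(k)}$. We know of no previous lower bound excluding $2^{O(k)}n^{O(1)}$.

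### New results

**Theorem 1.** For $k\ge1$ and $0<\varepsilon\le 6k+6$,
$$L(n,k)\le 2^{O(k^2(1+1/\varepsilon)^{2k+2})}\,n^{1+\varepsilon}.$$
In particular, $L(n,k)\le 2^{O(k^24^k)}n^2$.

**Theorem 2.** For $n\ge4$ and $1\le k\le\log n$, with absolute implied constants,
$$L(n,k)=n^{\Theta(1+k/\Lambda)},\qquad\text{where }\Lambda=\log\Bigl(2+\frac{\log n}{k}\Bigr).$$

**Corollary 3.**

1. $L(n,k(n))$ is polynomially bounded if and only if $k(n)=O(\log\log n)$.
2. $L(n,\lfloor\log n\rfloor)=n^{\Theta(\log n)}$.
3. Fix $a\ge2$. The least function $f$ with $L(n,k)\le f(k)n^a$ for all $n$ satisfies $f(k)=2^{2^{\Theta(k/a)}}$ for all sufficiently large $k$.

### Where the ideas come from

Our starting point is Razgon's analysis of OBDDs for CNFs of bounded treewidth [11]. Sweeping through a tree of width $k$ costs $O(k)$ bits of memory per level. His matching-width argument shows that every variable order must pay $\Omega(k)$ bits per level: at some moment one subtree is at its peak cost while the others contribute a further $\Omega(k)$.

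We apply this argument to the sequence of clauses along a path in a refutation, in place of a variable order. Resolution can evade it in one way, by remembering small subtrees at geometrically increasing depths. Section 3 turns this into the upper bound. Section 4 shows that no better saving is possible.

We also use the game view of resolution [10], the classical argument for pebbling trees [9], three-party secret sharing of circuits [6, 8], and random restrictions of relativized formulas in the style of [1, 4].

## 2. Resolution as programs

Clauses are non-tautological, and we assume that the input formula has no empty clause. The length of a derivation is its number of clauses. Allowing weakening does not shorten refutations.

A *state* $\rho$ is a partial assignment. It corresponds to the clause $\neg\rho$ consisting of all literals that $\rho$ falsifies.

A *program* is a finite DAG with one source whose nodes are labelled by states. Its size is its number of nodes. A non-sink node with state $\rho$ does one of two things:

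- It *forgets*: it has one successor, whose state is contained in $\rho$.
- It *queries* a variable $x\notin\operatorname{dom}\rho$: it has two successors, whose states are contained in $\rho\cup\{x=0\}$ and $\rho\cup\{x=1\}$ respectively.

These steps are weakening and resolution read backwards. So if the source has state $\rho$ and every sink falsifies a clause of $G$, then a subclause of $\neg\rho$ has a derivation from $G$ whose length is at most the size of the program. Conversely, a refutation is such a program with empty source state.

Suppose a state $\kappa$ contains the source state of a program. To *run the program in context $\kappa$*, keep only the branch consistent with $\kappa$ at each query to a variable of $\kappa$. Then delete unreachable nodes and add $\kappa$ to every state. All remaining states are consistent, and the size does not increase.

## 3. The upper bound

Let $F$ be unsatisfiable with incidence treewidth at most $k$, and put $w=2k+2\ge4$. Take a tree decomposition of width at most $k$ whose tree $T$ has $O(n)$ nodes and maximum degree at most 3. Assign each edge of the incidence graph to one node whose bag contains both its ends.

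Let $X\subseteq V(T)$.

- $V(X)$ is the set of variables having an edge assigned in $X$.
- For a clause $C$, $C_X$ is the subclause formed by the literals whose edges are assigned in $X$.
- $C$ is *interior* to $X$ if $C_X=C$.
- A variable or clause is on the *boundary* of $X$ if it has edges assigned both inside and outside $X$.

### 3.1 Pieces and evaluators

**Lemma 4.** There is a rooted hierarchy of subsets of $V(T)$, called *pieces*, with root $V(T)$ and singleton leaves, with the following properties. Each piece has at most $w$ boundary elements. Each non-singleton piece $X$ is partitioned into at most 7 children, each of size at most $|X|/2$.

*Proof.* We maintain that each non-singleton piece is a subtree with at most two tree edges leaving it. The boundary of any piece then lies in at most two bags.

Let $a,b$ be the ends in $X$ of the leaving edges, choosing missing ones arbitrarily. Let $c$ be a centroid of $X$, and let $d$ be the node of the $a$–$b$ path nearest to $c$. The children of $X$ are $\{c\}$, $\{d\}$, and the at most five components of $X-\{c,d\}$.

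If $c\ne d$, a component adjacent to both contains neither $a$ nor $b$. Any other component has one edge to $\{c,d\}$ and contains at most one of $a,b$. So the invariant is preserved. ∎

For $1\le r\le|X|$, let $\mathcal P(X,r)$ be the partition of $X$ into the maximal pieces of size at most $|X|/r$. These lie at most $\log r+1$ levels below $X$, and increasing $r$ refines the partition. Moreover,
$$|\mathcal P(X,r)|\le14r. \tag{1}$$
To see this, note that for each $j\ge0$ the subpieces with size in $(2^j|X|/r,\,2^{j+1}|X|/r]$ are disjoint. So at most $2r$ subpieces are larger than $|X|/r$, and each has at most 7 children.

Let $\beta$ be an assignment to the boundary variables of $X$, and let $S$ be a set of boundary clauses. The pair $(\beta,S)$ is a *type* of $X$ if some extension of $\beta$ to $V(X)$ satisfies all interior clauses and satisfies $C_X$ for every $C\in S$. These are the usual dynamic-programming states [13]. There are at most $2^w$ types, and shrinking $S$ preserves being a type.

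The *record* of $(\beta,S)$ consists of $\beta$ together with the assignments falsifying $C_X$ for all boundary clauses $C\notin S$. It does not say which literals satisfy the clauses in $S$. A record may be inconsistent, in which case it never occurs in a state.

An *evaluator* for $X$ with *base* $\rho$ is a program with source state $\rho$ whose sinks are of two kinds:

- A *dead* sink falsifies a clause of $F$ or a previously derived clause.
- An *exit* is labelled by a type of $X$. Its state is the union of $\rho$ and the record of that type.

We merge exits with the same type. The base is empty unless stated otherwise. Since $F$ is unsatisfiable, the root piece has no types, so an evaluator for it yields a refutation.

A singleton piece has an evaluator of size at most $2^{w+1}$: query its at most $k+1$ variables, and then stop at a dead sink or forget down to an exit.

**Lemma 5 (sweep).** Let $\mathcal Q$ be a partition of $X$ into pieces at most $d$ levels below $X$. Suppose each has an evaluator with base $\rho$ and size at most $e$. Then $X$ has an evaluator with base $\rho$ and size at most $2^{8wd}e$.

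Moreover, let $C$ be a boundary clause of $X$. If, for some $Y\in\mathcal Q$, every exit $(\beta,S)$ of the evaluator of $Y$ has $C\in S$, then the same holds for the evaluator of $X$.

*Proof.* By induction it suffices to combine evaluators for the children $Y_1,\dots,Y_p$ of $X$. Run them in succession, each in the context of the state at which the previous one exited. This uses at most $\sum_{j=0}^{6}2^{wj}$ copies of evaluators.

Suppose the runs exit with types $(\beta_j,S_j)$. The current state contains all their records, so the $\beta_j$ are consistent. Call a clause *served* if it is interior to some $Y_j$ or belongs to some $S_j$.

A variable shared by two children is on the boundary of both. Hence the assignments witnessing the types combine into an assignment to $V(X)$ that satisfies $C_X$ for every served clause $C$. If $C$ is not served, the current state falsifies $C_X$.

So if some interior clause of $X$ is not served, we have a dead sink. Otherwise, the boundary values and the served boundary clauses form a type of $X$ whose record is contained in the current state. We forget down to its exit.

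The exits add at most $2^w$ nodes, so the size grows by a factor of at most $2^{8w}$ per level. The last assertion follows from the definition of served clauses. ∎

Sweeping from the singletons gives every piece $X$ an evaluator of size at most
$$2^{w+1}|X|^{8w}. \tag{2}$$
This recovers the known bound $n^{O(k)}$.

### 3.2 Proof of Theorem 1

We now build smaller evaluators. They use the sweep only to derive auxiliary clauses. Each auxiliary clause is derived once and can then be used in every context, so these costs add rather than multiply.

Put $\Gamma=(1+1/\varepsilon)^w$ and $A=2^{25w^2\Gamma}$. Define
$$g_1=3w,\qquad b_i=g_i/\varepsilon,\qquad r_i=2^{b_i},\qquad g_{i+1}=g_i+b_i+2w.$$
Then $b_{i+1}+2w=(1+1/\varepsilon)(b_i+2w)$. Hence $b_w\le3w\Gamma$ and $g_{w+1}\le6w^2\Gamma$.

We process the pieces in order of increasing size and prove the following.

> **Claim.** After deriving auxiliary clauses at an additional cost of $2^{O(w^2\Gamma)}|X|^{1+\varepsilon}$, we obtain an evaluator for $X$ of size at most $A|X|^{1+\varepsilon}$.

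If $|X|<r_w$, this follows from (2). Otherwise, let $C_1,\dots,C_q$ be the boundary clauses of $X$, where $q\le w$, and put $\mathcal P_i=\mathcal P(X,r_i)$.

**The evaluator.** First query the boundary variables, obtaining $\beta$. Then perform $q$ rounds. A *configuration* before round $i$ consists of:

- the assignment $\beta$;
- a set of *rejected* clauses among $C_1,\dots,C_{i-1}$;
- pairwise disjoint *witness* pieces $Y\in\mathcal P_1\cup\dots\cup\mathcal P_{i-1}$, each with a type $(\beta_Y,S_Y)$.

We maintain that each non-rejected $C_j$ with $j<i$ belongs to some $S_Y$. The state of the configuration consists of $\beta$, the records of the witnesses, and the assignments falsifying $(C_j)_X$ for the rejected clauses $C_j$.

Round $i$ does nothing if $C_i$ already belongs to some $S_Y$. Otherwise the state falsifies $(C_i)_Y$ for every witness $Y$. In that case, scan in a fixed order the pieces $Y\in\mathcal P_i$ that are disjoint from all witnesses. For each, run its evaluator in the current context. At an exit $(\beta_Y,S_Y)$, proceed as follows.

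- If $C_i\in S_Y$, add $Y$ with this type as a witness. Forget everything outside the state of the new configuration, and end the round.
- If $C_i\notin S_Y$, keep only the context and the assignment falsifying $(C_i)_Y$. Continue the scan.

The witnesses and the pieces to be scanned partition $X$. So if the scan finds no witness, the state falsifies $(C_i)_X$, and we reject $C_i$.

After the last round, let $\rho$ be the state and let $S$ be the set of non-rejected boundary clauses. If $(\beta,S)$ is a type of $X$, then $\rho$ contains its record, and we forget down to its exit. Otherwise we derive a subclause of $\neg\rho$ as an auxiliary clause, as described below. This makes the node a dead sink.

**Size of the evaluator.** Let $R_i$ be the number of configurations before round $i$, with $R_{q+1}$ counting the final ones. We have $R_1\le2^w$, and (1) gives
$$R_{i+1}\le R_i(1+14r_i2^w)\le R_i\,r_i\,2^{2w}.$$
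By induction, $28wR_i\le2^{g_i}=r_i^{\varepsilon}$.

The context in which a piece $Y$ is evaluated is determined by $Y$ and the configuration. So one copy of its evaluator per configuration suffices. All these copies have total size at most
$$\sum_{i\le q}R_i\cdot14r_i\cdot A\Bigl(\frac{|X|}{r_i}\Bigr)^{1+\varepsilon}\le\frac A2\,|X|^{1+\varepsilon}.$$
The initial queries, the configuration nodes and the exits add at most $3\cdot2^w+\sum_iR_i\le A/2$ nodes.

**The auxiliary clauses.** Consider a final configuration with state $\rho$ for which $(\beta,S)$ is not a type. Let $\mathcal Q$ consist of its witnesses and the members of $\mathcal P_w$ disjoint from them.

Give each witness the one-node evaluator with base $\rho$ that exits with the stored type. This is valid because $\rho$ contains the record. For the other members of $\mathcal Q$, run their existing evaluators in context $\rho$. Lemma 5 gives an evaluator for $X$ with base $\rho$ and size at most $2^{8w(b_w+1)}A|X|^{1+\varepsilon}$.

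Any exit $(\beta',S')$ of this evaluator has $\beta'=\beta$, since its state contains $\rho$. It also has $S'\supseteq S$, by the last assertion of Lemma 5. Such an exit would make $(\beta,S)$ a type. So all sinks are dead, and we obtain a derivation of a subclause of $\neg\rho$.

This derivation uses only $F$ and the auxiliary clauses of smaller pieces. There are at most $2^{g_{w+1}}$ final configurations, which proves the Claim.

**Summing up.** The pieces at depth $d$ are disjoint and have size at most $|V(T)|/2^d$. Therefore
$$\sum_X|X|^{1+\varepsilon}\le\frac{|V(T)|^{1+\varepsilon}}{1-2^{-\varepsilon}}\le 2^{O(w)}\,\Gamma\, n^{1+\varepsilon},$$
using $\varepsilon\le3w$. The auxiliary derivations and the evaluator of the root together give a refutation of length $2^{O(w^2\Gamma)}n^{1+\varepsilon}$. ∎

## 4. The lower bound

We construct a formula $B$ on a tree of height $h$, with a width parameter $N$. We show that every refutation of $B$ contains a clause of large *cost*. We then transform $B$ so that large cost forces large length.

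### 4.1 The base formula

**Links.** By Spielman [14], for every message length $m$ there is a binary code of length $O(m)$ and relative distance $\Omega(1)$ that has an encoding circuit of size $O(m)$. Append to each codeword its complement. We obtain an absolute constant $\gamma>0$ and encodings
$$E:\{0,1\}^m\to\{0,1\}^{\ell},\qquad m\le\ell=O(m),$$
with circuits of size $O(m)$ and the following property. For $a\ne a'$, more than $4\gamma\ell$ positions $j$ have $E(a)_j=0$ and $E(a')_j=1$.

A *link* of length $\ell$ has two *sides*, each consisting of $\ell$ Boolean variables called *ports*. The two ports $p,p'$ in the same position form a *wire*, which has the clause $p\vee p'$.

For a message $a$, the *target* of the first side is $E(a)$, and the target of the second side is the complement of $E(a)$. An assignment to a side *fits* a target if it has

- at most $\gamma\ell$ *extra zeros*, meaning zeros where the target is 1, and
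- at most $2\gamma\ell$ *extra ones*, meaning ones where the target is 0.

**Lemma 6.**

(a) If the two sides fit targets coming from different messages, then some wire clause is false.

(b) Give the two sides complementary targets, and take a partial assignment that falsifies no wire clause. Suppose one side has at most $\gamma\ell$ assigned ports. Suppose the opposite side either has at most $\gamma\ell$ assigned ports, or is fully assigned and fits its target. Then the former side can be completed to fit its target without falsifying a wire clause.

*Proof.* (a) Both targets are 0 in more than $4\gamma\ell$ positions, and there are at most $4\gamma\ell$ extra ones in total.

(b) Give each unassigned port its target value, unless the opposite port is 0, in which case give it the value 1. This creates no new extra zeros. Under either hypothesis on the opposite side, it creates at most $\gamma\ell$ new extra ones. ∎

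**The tree.** Call a relation $R\subseteq\{0,1\}^P$ *simple* if $|P|\le N$ and $R$ is accepted by a nondeterministic circuit with at most $N$ gates of fan-in at most two.

Let $D$ be a large constant divisible by 3, fixed below, and let $N\ge D^2$. In this section, $T$ is the complete $D$-ary tree of height $h$. Working downwards, we give each node $t$ a set $P_t$ of ports, numbered consecutively from 0, and a simple relation $R_t$ on $P_t$. The root has no ports and has the empty relation.

Given $P_t$ and $R_t$ at an internal node, we define the data of its children in three steps.

*Step 1: inherited ports.* The port numbered $j$ in $P_t$ is inherited by child number $j\bmod D$, where it receives the number $\lfloor j/D\rfloor$.

*Step 2: sharing the circuit.* Introduce a hidden bit $y$ for each input and gate of the circuit for $R_t$. Over $\mathbb F_2$, acceptance is expressed by at most $N+1$ equations of degree at most two, each in at most three hidden bits, together with an equation $y_p+p=0$ for each $p\in P_t$.

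Split the children into $D/3$ groups, and index each group by $\mathbb Z_3$. Distribute the circuit equations evenly among the groups. Give the equation of a port to the group containing the child that inherits it.

Write each hidden bit as a sum of three *shares*, $y=y^0+y^1+y^2$. An equation $Q=0$ then becomes $Q_0+Q_1+Q_2=0$, where $Q_i$ uses only shares with superscripts $i$ and $i+1$. This is possible because the degree is at most two. In a port equation, put the term $p$ into the $Q_i$ whose index is that of the child inheriting $p$.

Introduce three *masks* $m_Q^0,m_Q^1,m_Q^2$ for each equation $Q$. Child $i$ of the group holding $Q$ receives the *local equation*
$$Q_i+m_Q^i+m_Q^{i+1}=0.$$
This child *sees* those two masks, and shares $i$ and $i+1$ of every hidden bit in $Q$. A *view* of a child is an assignment to all the shares and masks it sees. The following hold.

- **(V1)** If an assignment to $P_t$ and to all shares and masks satisfies all local equations, then its restriction to $P_t$ lies in $R_t$.
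- **(V2)** For any values of a child's inherited ports, some view satisfies that child's local equations.
- **(V3)** Let $x\in R_t$. Any view of a single child that satisfies its local equations under $x$ extends to an assignment of all shares and masks satisfying all local equations under $x$.

For (V1), add the three local equations of each $Q$. For (V2), choose the masks appropriately.

For (V3), take hidden bits witnessing $x\in R_t$. The child misses at least one share of each, so the shares can be completed to have these sums. For an equation of the child's own group, choose the unseen mask to satisfy a second local equation. For any other equation, choose the masks to satisfy two local equations. In both cases the third follows by addition.

*Step 3: links between siblings.* For each share or mask, list the children that see it, and include it in the *message* between each two consecutive children on the list. Append $\lceil N/D^2\rceil$ zeros to the message of every pair of children.

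For every pair of children, create a link with fresh ports for messages of that length. Each of the two children *owns* one side, and its view determines a target for that side. We call $t$ the *home* of these wires and ports.

For a child $u$, let $P_u$ consist of its inherited ports followed by the ports it owns, with each side numbered consecutively. An assignment to $P_u$ belongs to $R_u$ if there is a view of $u$ for which the local equations of $u$ hold and every side owned by $u$ fits its target.

**The relations remain simple.** A child has $O(N/D)$ local equations and sees $O(N/D)$ bits. Each of these bits is in at most two of its messages. So its links have total length $O(N/D)$. Encoding and counting have linear-size circuits. Hence $R_u$ has $O(N/D)$ ports and a nondeterministic circuit of size $O(N/D)$, with constants independent of $D$.

Fix $D$ large enough that $R_u$ is simple and $1/(D-1)\le\gamma/4$. From now on, implied constants may depend on $D$ and $\gamma$.

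**The formula.** The variables of $B$ are the ports. Shares and masks serve only to define the relations. The clauses of $B$ are:

- all wire clauses;
- for each leaf $\lambda$ and each assignment $\xi\notin R_\lambda$ to $P_\lambda$, the clause $\neg\xi$.

Each port belongs to $P_\lambda$ for exactly one leaf $\lambda$. Let $V_t$ be the set of ports at the leaves of the subtree of $t$, so that $P_t\subseteq V_t$. Let $B_t$ consist of the clauses of $B$ whose variables all lie in $V_t$.

**Lemma 7.** If an assignment to $V_t$ satisfies $B_t$, then its restriction to $P_t$ lies in $R_t$. In particular, $B$ is unsatisfiable.

*Proof.* This is immediate at a leaf. At an internal node, induction gives a witnessing view for each child. By Lemma 6(a), these views agree on all messages. So they come from one assignment to the shares and masks, and (V1) applies. ∎

Two ports of $P_t$ reach the same descendant at distance $d$ exactly when their numbers are congruent modulo $D^d$. This gives the following property.

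> **(Spread)** Let $u$ lie at distance $d$ below $t$. Then $V_u$ contains at most $\ell D^{-d}+1$ ports of any side of length $\ell$ owned by $t$. If $D^d\ge N$, then $V_u$ contains at most one port of $P_t$.

### 4.2 The adversary

Let $\rho$ be a state on the ports. We define, from the leaves upwards, which nodes $\rho$ *triggers*. A port of $V_t$ is *covered at $t$* if it is assigned by $\rho$ or lies in $V_u$ for a triggered proper descendant $u$ of $t$. The node $t$ is triggered if at least one of the following holds.

- **(T1)** $t$ is a leaf and $\rho$ sets a port of $P_t$ to 1.
- **(T2)** At least two children of $t$ are triggered.
- **(T3)** Some side owned by $t$, of length $\ell$, has more than $\gamma\ell$ ports covered at $t$.

Define the *closure*
$$\operatorname{cl}(\rho)=\operatorname{dom}\rho\ \cup\bigcup_{t\text{ triggered}}V_t.$$
Whether $t$ is triggered depends only on the restriction of $\rho$ to $V_t$. Triggering and closure are monotone in the pair of sets $(\operatorname{dom}\rho,\rho^{-1}(1))$.

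Call $t$ *open* if neither $t$ nor any ancestor of $t$ is triggered. A side of length $\ell$ owned by an open node has at most $\gamma\ell$ ports in $\operatorname{cl}(\rho)$.

**Lemma 8.** Let $\sigma$ be an assignment to $\operatorname{cl}(\rho)$ that falsifies no clause of $B$, and let $t$ be open.

(a) Every $x\in R_t$ consistent with $\sigma$ extends to an assignment to $V_t$ that satisfies $B_t$ and is consistent with $\sigma$.

(b) Suppose $t$ is not the root and all its siblings are open. Then $\sigma$ extends to $\operatorname{cl}(\rho)\cup V_t$ without falsifying a clause, in such a way that every new zero is at a port owned by $t$ or by a descendant of $t$.

*Proof.* (a) We use induction on the height of $t$. For a leaf there is nothing to prove. Otherwise, at most one child of $t$ is triggered, and the others are open.

If a child $u_0$ is triggered, then $\sigma$ assigns all of $V_{u_0}$ and satisfies $B_{u_0}$. Lemma 7 gives a view witnessing $\sigma|_{P_{u_0}}\in R_{u_0}$. If no child is triggered, take a view of any one child, using (V2). In both cases, (V3) extends the view to an assignment of all shares and masks that satisfies all local equations under $x$.

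This assignment gives complementary targets to the two sides of every link with home $t$. Use Lemma 6(b) to complete the sides owned by open children, one at a time. Together with $x$, this gives each open child $u$ an element of $R_u$ consistent with $\sigma$. Apply the induction hypothesis to these children.

(b) Set the unassigned inherited ports of $t$ to 1, and choose a view of $t$ by (V2). Complete the sides owned by $t$ using Lemma 6(b), which applies because $t$ and its siblings are open. We obtain an element of $R_t$ and falsify no wire clause leaving $V_t$. Now apply (a). ∎

**Cost.** Form a tree $T^+$ by hanging a path of $N$ new nodes below each leaf of $T$. The *end* of a port is the bottom node of the path below its leaf.

The *skeleton* $K(\rho)$ consists of the homes of all ports assigned by $\rho$, the ends of all ports set to 1 by $\rho$, and all their ancestors in $T^+$. Define
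$$\operatorname{cost}(\rho)=|\operatorname{dom}\rho|+|K(\rho)|.$$

**Lemma 9.** Suppose $B$ has a refutation in which all states have cost at most $C$. Then there is a finite sequence of pairs $(\rho_i,Z_i)$, where $\rho_i$ is a state of cost at most $C+h+N+2$ and $Z_i$ is a set of ports, such that:

- **(S1)** $\rho_0$ is empty, and the last state triggers the root.
- **(S2)** $\rho_i^{-1}(0)\subseteq Z_i\subseteq\operatorname{cl}(\rho_i)$.
- **(S3)** If $p\in Z_{i+1}\setminus Z_i$, then $\rho_i$ triggers the owner of $p$ or an ancestor of that owner.

*Proof.* We walk through the refutation from its source. At a node with state $\rho$, we maintain an assignment $\sigma\supseteq\rho$ with domain $\operatorname{cl}(\rho)$ that falsifies no clause. At each such node we append $(\rho,\sigma^{-1}(0))$ to the sequence. Initially $\rho$ and $\sigma$ are empty. At a forgetting step we restrict $\sigma$ to the new closure.

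Suppose the node queries $p$. Put $\rho^+=\rho\cup\{p=1\}$. Its cost exceeds that of $\rho$ by at most $h+N+2$. Only nodes on the path from the root to the leaf of $p$ can be triggered by $\rho^+$ but not by $\rho$.

*Case 1: $p\in\operatorname{cl}(\rho)$.* Let $u$ be the highest node on this path that is triggered by $\rho$. Proceeding upwards from $u$, we see that its proper ancestors have the same covered ports and the same triggered children under $\rho^+$ as under $\rho$. Hence $\operatorname{cl}(\rho^+)=\operatorname{cl}(\rho)$.

*Case 2: $p\notin\operatorname{cl}(\rho)$.* Append the extra pair $(\rho^+,\sigma^{-1}(0))$. Let $t$ be the highest node on the path that is triggered by $\rho^+$. It exists by (T1). If $t$ is the root, stop.

Otherwise, $\rho^+$ does not trigger the parent of $t$, so by (T2) it triggers no sibling of $t$. Thus $t$ and its siblings are open for $\rho$. Extend $\sigma$ by Lemma 8(b) to $\operatorname{cl}(\rho)\cup V_t=\operatorname{cl}(\rho^+)$.

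In both cases, follow the answer $\sigma(p)$ to the next state $\rho'$. By monotonicity, $\operatorname{cl}(\rho')\subseteq\operatorname{cl}(\rho^+)$, so we can restrict $\sigma$ to $\operatorname{cl}(\rho')$.

The walk cannot reach a sink, because $\sigma$ falsifies no clause. So it stops with the root triggered, which gives (S1). Property (S2) holds by construction, and (S3) follows from Lemma 8(b). ∎

### 4.3 Every level adds to the peak cost

This subsection is the analogue of Razgon's matching-width induction. Put
$$M=\frac{\gamma N}{4D^2},\qquad \alpha=\frac{M}{2\log(2+h/M)}.$$
Every link length $\ell$ satisfies $\gamma\ell\ge4M$, and $\alpha\le M$. For the rest of Section 4, assume that $N$ is at least a sufficiently large constant and that
$$N\le h,\qquad \alpha\ge6. \tag{3}$$
In particular, $M\ge\max\{2,\lceil\log_DN\rceil\}$.

For $t\in T$, let $\operatorname{cost}_t(\rho)$ be the number of assigned ports owned by $t$ or its descendants, plus the number of skeleton nodes in the subtree of $T^+$ rooted at $t$. Call $t$ *dirty* if $\operatorname{cost}_t(\rho)\ge2M$, and *clean* otherwise. We use two facts.

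- All proper ancestors of a dirty node are dirty and belong to the skeleton.
- Every triggered node is dirty. Indeed, a lowest triggered node in its subtree either satisfies (T1), which gives $N\ge 2M$ skeleton nodes, or owns more than $4M$ assigned ports.

Fix a sequence as in Lemma 9, and call its indices *times*. Write $\operatorname{ht}(t)$ for the height of $t$ in $T$.

**Lemma 10.** Suppose $t$ is clean at time $i_0$ and triggered at time $i_1>i_0$, and that no proper ancestor of $t$ is triggered during $[i_0,i_1)$. Then $\operatorname{cost}_t(\rho_i)\ge\alpha\operatorname{ht}(t)$ for some $i\in(i_0,i_1]$.

*Proof.* We use induction on $\operatorname{ht}(t)$. Height 0 is trivial. We may assume that $i_1$ is the first time after $i_0$ at which $t$ is triggered.

Call a proper descendant $u$ of $t$ *marked* if it is triggered at some time $i\in(i_0,i_1]$ and is dirty throughout $[i,i_1]$. Every proper descendant triggered at time $i_1$ is marked. Let $U$ be the set of marked nodes with no marked proper ancestor.

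For $u\in U$, let $s(u)$ be the last time in $[i_0,i_1]$ at which $u$ is clean. Then $u$ is triggered at some time in $(s(u),i_1]$.

No proper ancestor $v$ of $u$ is triggered during $[s(u),i_1)$. For $t$ and its ancestors this holds by assumption. If $v$ were strictly between $t$ and $u$, it would be dirty when triggered and would stay dirty until $i_1$, because $u$ does. Then $v$ would be marked, contradicting $u\in U$.

So the induction hypothesis applies to $u$ with starting time $s(u)$. By choosing the node with the latest $s(u)$, we obtain:

> **(∗)** For every nonempty $U'\subseteq U$, there are a node $u\in U'$ and a time in $(i_0,i_1]$ at which $\operatorname{cost}_u\ge\alpha\operatorname{ht}(u)$ and all nodes of $U'$ are dirty.

Suppose $t$ is triggered by (T2) at time $i_1$. Apply (∗) to two triggered children. At the resulting time,
$$\operatorname{cost}_t\ge\alpha(\operatorname{ht}(t)-1)+2M\ge\alpha\operatorname{ht}(t).$$

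Now suppose $t$ is triggered by (T3), on a side of length $\ell$. At time $i_0$, no node comparable with $t$ is triggered and $t$ is clean. By (S2), fewer than $2M$ ports of the side lie in $Z_{i_0}$. By (S3), no further port of the side enters $Z_i$ up to time $i_1$. So $\rho_{i_1}$ sets fewer than $2M\le\gamma\ell/2$ ports of the side to 0.

Every other covered port of the side lies in $V_u$ for a triggered proper descendant $u$. For ports set to 1 this follows from (T1). Let $u_1,\dots,u_J$ be the nodes $u\in U$ for which $V_u$ meets the side. Order them so that their distances from $t$ satisfy $1\le d_1\le\dots\le d_J$. By (Spread),
$$\frac{\gamma\ell}{2}<\sum_{j=1}^J\bigl(\ell D^{-d_j}+1\bigr). \tag{4}$$

Fix $j$ with $2\le j\le J$, and apply (∗) to $\{u_1,\dots,u_j\}$. At the resulting time, one of these nodes contributes at least $\alpha(\operatorname{ht}(t)-d_j)$ to $\operatorname{cost}_t$.

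Each of the other nodes $u_m$ contributes at least $2M$ from its own subtree. Its proper ancestors at distance at least $\lceil\log_DN\rceil$ below $t$ contribute at least $d_m-M$ further skeleton nodes. By the second part of (Spread), these ancestors are distinct for different $m$. They also lie outside the subtrees of $u_1,\dots,u_j$. Since the distances are sorted, at that time
$$\operatorname{cost}_t\ge\alpha(\operatorname{ht}(t)-d_j)+\sum_{m<j}(M+d_m).$$

We are therefore done unless
$$\alpha d_j>\sum_{m<j}(M+d_m)\qquad\text{for all }2\le j\le J. \tag{5}$$

Assume (5). Since $\alpha\le M$, we get $d_j\ge j$ for all $j$. Then (4) gives
$$\frac{\gamma\ell}{2}<\frac{\ell}{D-1}+J\le\frac{\gamma\ell}{4}+J,$$
so $J>M$. By induction on $j$, (5) also gives $M+d_j\ge M(1+1/\alpha)^{j-1}$. Using $(1+1/\alpha)^\alpha\ge2$ and $J-1\ge M/2$, we obtain
$$M+h\ \ge\ M+d_J\ \ge\ M\,2^{M/(2\alpha)}=2M+h.$$
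This is a contradiction. ∎

Apply Lemma 10 to the root. By (3), $h+N+2\le3h\le\alpha h/2$. Together with Lemma 9, this proves:

**Proposition 11.** Every refutation of $B$ contains a state of cost at least $\alpha h/2$.

### 4.4 From cost to length

A *copy* of a node $t\in T^+$ at depth $d$ is a pair $(t,z)$ with $z\in\{0,1\}^d$. The copies form a tree $\widehat T$: if $u$ is a child of $t$, then $(u,z0)$ and $(u,z1)$ are children of $(t,z)$. We call these two children *twins*.

The formula $\widehat B$ has the following variables:

- $a_v$ for each copy $v$, meaning that $v$ is *active*;
- a selector $s_{e,v}$ for each wire $e$ and each copy $v$ of its home;
- $x_{p,v',b}$ for each port $p$, each copy $v'$ of its end, and each bit $b$.

The *block* $(e,v)$ consists of the variables $x_{p,v',b}$ with $p\in e$ and $v'$ below $v$. For such $p$ and $v'$, we also write $s_{p,v'}$ for $s_{e,v}$. The blocks partition the $x$-variables.

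The clauses are as follows.

1. The root copy is active. The parent of an active copy is active. For twins $v_0,v_1$ with parent $v$, we have $a_v\to a_{v_0}\vee a_{v_1}$ and $\neg a_{v_0}\vee\neg a_{v_1}$.

2. For each block $(e,v)$ and each bit $b$,
$$a_v\wedge(s_{e,v}=b)\ \to\ \bigvee x_{p,v',b},$$
where the disjunction ranges over the variables of the block with last index $b$.

3. For each variable in that disjunction,
$$a_v\wedge(s_{e,v}=b)\wedge x_{p,v',b}\ \to\ a_{v'}.$$

4. For each leaf $\lambda$ of $T$, each copy $v'$ of the bottom of its added path, each $\xi\notin R_\lambda$, and each choice of bits $(b_p)_{p\in P_\lambda}$,
$$\neg\Bigl(a_{v'}\wedge\bigwedge_{p\in P_\lambda}\bigl(s_{p,v'}=b_p\ \wedge\ x_{p,v',b_p}=\xi(p)\bigr)\Bigr).$$

**Lemma 12.** The formula $\widehat B$ is unsatisfiable, has $2^{O(h)}$ variables and clauses, and has incidence treewidth $O(N)$.

*Proof.* In a satisfying assignment, each node of $T^+$ would have exactly one active copy. Give each port $p$ the value of $x_{p,v',b}$, where $v'$ is the active copy of its end and $b$ is the value of $s_{p,v'}$. Clauses 2 and 3 then imply the wire clauses of $B$, and clauses 4 imply its leaf clauses. This contradicts Lemma 7.

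There are $2^{O(h+N)}$ copies, and each accounts for $2^{O(N)}$ variables and clauses. Since $N\le h$, the size bound follows.

We build a tree decomposition on $\widehat T$. The bag of a copy $v$ contains $a_v$ and the activity variables of its children. If $v$ is a copy of an end, the bag also contains all variables $x_{p,v,b}$.

For each block $(e,v)$, take $a_v$, $s_{e,v}$ and the block's two clauses of kind 2. Add these four elements to every bag on the paths from $v$ down to the copies, below $v$, of the ends of the ports of $e$. At most $(D+1)N$ blocks contribute to any bag, so all bags have size $O(N)$. Each element occupies a connected set of bags.

The variables of each remaining clause lie together in one bag. Attach a duplicate of that bag with the clause added. ∎

**Lemma 13.** Let $W$ be a positive integer. If $\widehat B$ has a refutation of length less than $(4/3)^W$, then $B$ has a refutation in which every state has cost at most $22W$.

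*Proof.* Choose a random restriction as follows.

- Activate the root. Working downwards, use a fair coin to activate one of each pair of twins whose parent is active. All other copies are inactive. Set the variables $a_v$ accordingly.
- Set all selectors independently and uniformly.
- Consider each block $(e,v)$ with $v$ active, and let $b$ be its selector value. For each $p\in e$, leave $x_{p,v',b}$ unassigned for the active copy $v'$, and rename this variable $p$. Set the other variables of the block with last index $b$ to 0.
- Set all remaining $x$-variables independently and uniformly.

The restricted formula is $B$, so the refutation restricts to a refutation of $B$.

Fix a clause $\neg\kappa$ of the original refutation. Call it *bad* if the restriction does not satisfy it and its restricted state $\rho$ has cost greater than $22W$. We show that this has probability at most $(3/4)^W$. A union bound then proves the lemma.

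*Case 1: $\kappa$ assigns variables in at least $W$ blocks.* Choose one assigned variable $x_{p,v',b}$ in each such block, and condition on the active copies. With probability $1/2$, the selector of the block differs from $b$, and then the variable receives a fair bit. So each block independently satisfies the clause with probability at least $1/4$. The clause is bad with probability at most $(3/4)^W$.

*Case 2: $\kappa$ assigns variables in fewer than $W$ blocks.* For each such block $(e,v)$, select the copy $v$. In addition, for each $p\in e$ and each bit $b$, if $\kappa$ sets exactly one variable of the form $x_{p,v',b}$ in this block to 1, select that copy $v'$.

Let $H$ be the subtree of $\widehat T$ formed by the selected copies and their ancestors. It depends only on $\kappa$ and has at most $5W$ leaves.

Suppose the restriction does not satisfy the clause. Then $|\operatorname{dom}\rho|\le2W$, and the active copy of the home of each assigned port is selected. If $\rho(p)=1$, then the active copy of the end of $p$ is selected too. This is because the other variables of that block with the same indices $p$ and $b$ were set to 0, so $\kappa$ sets none of them to 1. Hence $|K(\rho)|$ is at most the number of active nodes of $H$.

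The number of twin pairs contained in a nonempty $H$ is less than its number of leaves. So the root and the active nodes whose twin lies in $H$ number at most $5W$ in total.

To count the other active nodes, expose the coins from the top down. A *trial* occurs at each node of $H$ whose parent is active and whose twin is outside $H$. The trial succeeds, with probability $1/2$, if that node becomes active.

The failed nodes form an antichain in $H$, so there are at most $5W$ failures. Thus $15W$ successes can occur only if at least $15W$ of the first $20W$ trials succeed, where we pad the sequence with fresh coins if necessary. By Hoeffding's inequality, this has probability at most $e^{-5W/2}\le(3/4)^W$. Outside this event,
$$\operatorname{cost}(\rho)\le2W+5W+15W=22W.\qquad∎$$

Let $W$ be the largest integer smaller than $\alpha h/44$. Proposition 11 and Lemma 13 give:

**Proposition 14.** Under assumption (3), every resolution refutation of $\widehat B$ has length $2^{\Omega(\alpha h)}$.

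## 5. Proofs of Theorem 2 and Corollary 3

**Upper bound in Theorem 2.** Put $y=(\log n)/k\ge1$, so that $\Lambda=\log(2+y)$. Apply Theorem 1 with $\varepsilon=(6k+6)/\Lambda$. Then
$$(1+1/\varepsilon)^{2k+2}\le e^{\Lambda/3}\le\sqrt{2+y}=O(y/\Lambda).$$
The first factor in Theorem 1 is therefore $2^{O(k^2y/\Lambda)}=n^{O(k/\Lambda)}$. Hence $L(n,k)\le n^{1+O(k/\Lambda)}$.

**Lower bound in Theorem 2.** Suppose first that $k/\Lambda$ exceeds a sufficiently large absolute constant. Take $N=\lfloor k/c_0\rfloor$ and $h=\lfloor(\log n)/c_0\rfloor$. By Lemma 12, the constant $c_0$ can be chosen so that $\widehat B$ has at most $n$ variables and clauses and incidence treewidth at most $k$.

Then $N$ is large, $N\le h$, and $\alpha=\Theta(k/\Lambda)$ is at least 6. So (3) holds, and Proposition 14 gives $L(n,k)\ge n^{\Omega(k/\Lambda)}$.

If $k/\Lambda$ is bounded by that constant, use the minimally unsatisfiable formula
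$$x_1\wedge(\neg x_1\vee x_2)\wedge\dots\wedge(\neg x_{m-1}\vee x_m)\wedge\neg x_m$$
with $m=\lfloor(n-1)/2\rfloor$. It has incidence treewidth 1 and gives $L(n,k)\ge n/2\ge\sqrt n$. ∎

**Proof of Corollary 3.** For $k\le\log n$, the ratio $k/\Lambda$ is bounded exactly when $k=O(\log\log n)$. Since $L$ is monotone in $k$, this gives part 1. Part 2 is the case $k=\lfloor\log n\rfloor$ of Theorem 2.

For the upper bound in part 3, apply Theorem 1 with $\varepsilon=a-1$.

For the lower bound, take $c>0$ such that $L(n,k)\ge n^{ck/\Lambda}$ in Theorem 2. Put $j=\lfloor ck/(a+1)\rfloor-1$ and $n=2^{2^j}$. For large $k$, we have $k\le\log n$ and $\Lambda\le j+1$. Hence $L(n,k)\ge n^{a+1}$, and so $f(k)\ge n=2^{2^{\Omega(k/a)}}$. ∎

**Remark.** The refutations of Theorem 1 may query a variable again after forgetting it, so they need not be regular. Our lower bound applies to regular resolution as well. We do not settle whether regular resolution has a fixed-parameter upper bound.
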